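\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bF}{\mathbf F}
\newcommand{\bC}{\mathbf C}
\newcommand{\cO}{\mathcal O}
\newcommand{\fp}{\mathfrak p}
\newcommand{\hh}{\hat h}

\title{The dynamical Bogomolov conjecture for lifts of Frobenius}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37P30, 37P55, 11G50, 13F35}
\keywords{canonical height, lift of Frobenius, dynamical Bogomolov conjecture,
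dynamical Manin--Mumford conjecture, Lehmer problem}

\begin{document}

\begin{abstract}
Let $f$ be an endomorphism of $\bP^N$ over a number field $K$ that reduces to a
Frobenius map at one finite place. We prove that the essential minimum of its
canonical height on a non-preperiodic irreducible $K$-subvariety of degree
$\delta$ is at least $c\,\delta^{-1-\varepsilon}$. This gives the dynamical
Bogomolov conjecture for $f$, and the dynamical Lehmer conjecture up to
$\varepsilon$. For every lift of Frobenius over $\bC_p$, we also prove the
dynamical Manin--Mumford conjecture and its analogue for full backward orbits.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a number field, and let $f$ be an endomorphism of $\bP^N_K$ of degree
at least $2$. Its canonical height $\hh\colon\bP^N(\overline K)\to\mathbf R_{\geq0}$
satisfies $\hh\circ f=\deg(f)\,\hh$ and vanishes exactly at the preperiodic
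points (cf.\ \cite{CaSi}). The \emph{essential minimum} of a subvariety
$V\subset\bP^N_K$ is
\[
\mu(V)\coloneqq\inf\bigl\{\theta>0:\{y\in V(\overline K):\hh(y)\leq\theta\}
\text{ is Zariski dense in }V\bigr\}.
\]
An irreducible subvariety $V$ is \emph{preperiodic} if only finitely many of the
varieties $f^j(V)$ are distinct. In that case $\mu(V)=0$.

\subsection{The dynamical Bogomolov and Lehmer problems}

Zhang \cite{Zh95b} conjectured, for all polarized endomorphisms, that $\mu(V)=0$
forces $V$ to be preperiodic. This is the \emph{dynamical Bogomolov conjecture}.
The \emph{dynamical Manin--Mumford conjecture} draws the same conclusion from a
Zariski dense set of preperiodic points, over any field of characteristic $0$.
Both statements have exceptions, which come from complex multiplication
\cite{GTZ}, and the problem is to decide for which maps they hold.

They hold for the multiplication maps of tori and abelian varieties
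\cite{Zh95a,Ul,Zh98}. Ghioca, Nguyen and Ye \cite{GNY} solved both problems on
$(\bP^1)^n$. On $\bP^N$ with $N\geq2$, the Manin--Mumford statement is known for
generic endomorphisms \cite{Fa}, and for polynomial maps of the plane under a
condition at infinity \cite{DFR}.

If $V$ is a closed point, the question is a quantitative one. The
\emph{dynamical Lehmer conjecture} (cf.\ \cite[Conjecture 3.25]{Si} for $N=1$)
predicts that $\hh(y)\geq c/D$ for every non-preperiodic point $y$ of degree $D$.
Bounds within a power of $\log D$ of this are known for tori and for abelian
varieties with complex multiplication \cite{Do,AD,DH}. For an arbitrary rational
function, Baker's count of small points \cite{Ba} gives a bound of the shape
$\exp(-O(D\log D))$. Habegger and Schmidt \cite{HS} obtained $c/D^2$ for certain
postcritically finite polynomials $z^p+\gamma$.

\subsection{Lifts of Frobenius}

\begin{definition}\label{def:lift}
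An endomorphism of $\bP^N$ over a non-archimedean valued field of residue
characteristic $p$ is a \textbf{lift of Frobenius} if it is given by forms
$F=(F_0,\dots,F_N)$ with integral coefficients, of degree a power $q>1$ of $p$,
such that $F_i\equiv x_i^q$ modulo the maximal ideal.

An endomorphism over a number field is of \textbf{Frobenius type} if, after a
finite extension and a linear change of coordinates, one of its iterates is a
lift of Frobenius at some finite place.
\end{definition}

This is a congruence condition at a single place, so maps of Frobenius type are
Zariski dense among the endomorphisms of any given prime power degree. The
polynomial $f(z)=z^{q}+\gamma$ is of Frobenius type whenever $\gamma$ is integral
at one place above $p$. Indeed, $f^n(z)\equiv z^{q^n}+f^n(0)$ at that place, and
$f$ permutes the residue field, so $f^n(0)\equiv0$ for some $n\geq1$.

For a lift of Frobenius over $\bC_p$, Xie \cite{Xi} proved that a subvariety with
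a Zariski dense set of \emph{periodic} points is periodic; see also the earlier
work of Medvedev and Scanlon \cite{MS}. He also treated subvarieties in which a
single \emph{coherent} backward orbit is dense, that is, a sequence $(y_n)$ with
$f(y_{n+1})=y_n$. These results do not cover strictly preperiodic points, the
whole tree of preimages of a point, or points of small height.

\subsection{Main results}

\begin{introthm}\label{thm:A}
Let $f$ be an endomorphism of $\bP^N_K$ of Frobenius type, and let
$\varepsilon>0$. There exists $c=c(f,K,\varepsilon)>0$ such that
\[
\mu(V)\geq c\,(\deg V)^{-1-\varepsilon}
\]
for every $K$-irreducible subvariety $V\subset\bP^N_K$ that is not preperiodic.
\end{introthm}

The exponent $1$ cannot be lowered, as the iterated preimages of a point show
when $N=1$. Applying the theorem to the union of the Galois conjugates of a
subvariety or of a point gives the following.

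\begin{corollary}\label{cor:main}
Let $f$ be of Frobenius type.
\begin{enumerate}
\item The dynamical Bogomolov conjecture holds for $f$: an irreducible
subvariety of $\bP^N_{\overline K}$ with essential minimum $0$ is preperiodic.
\item Every non-preperiodic $y\in\bP^N(\overline K)$ satisfies
$\hh(y)\geq c\,[K(y):K]^{-1-\varepsilon}$.
\end{enumerate}
\end{corollary}

In particular, (2) holds for $z^q+\gamma$ for every prime power $q$ and every
algebraic integer $\gamma$. This includes the polynomials of \cite{HS}.

The second theorem allows transcendental coefficients.

\begin{introthm}\label{thm:B}
Let $f$ be a lift of Frobenius on $\bP^N_{\bC_p}$, and let $S\subset\bP^N(\bC_p)$
be finite. Let $V$ be an irreducible subvariety of positive dimension. If
\[
V\cap\Bigl(\operatorname{Preper}(f)\cup\bigcup_{n\geq0}f^{-n}(S)\Bigr)
\]
is Zariski dense in $V$, then $V$ is preperiodic. In particular, the dynamical
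Manin--Mumford conjecture holds for $f$.
\end{introthm}

\subsection{Motivation and strategy of the proof}

Dobrowolski \cite{Do} bounds the Weil height by using the congruence
$s(x^p)\equiv s(x)^p \pmod p$ for many primes $p$. A map of Frobenius type
provides such a congruence at only one prime, and in general there is no group
law. We use the whole forward orbit $V_j=f^j(V)$ in place of the missing primes.

The global ingredient is Proposition~\ref{prop:tube}. It says that a variety with
small essential minimum, which is $p$-adically close to a scheme of the same
dimension and of degree about $\eta$, cannot have degree much larger than $\eta$.
This is a quantitative substitute for non-archimedean equidistribution \cite{Yu}.
We prove it with a determinant, as in Cantor and Straus \cite{CaSt}, formed from
the products of iterates used by Baker \cite{Ba} and Looper \cite{Lo}. It is
applied twice.
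\begin{itemize}
\item \textbf{Congruences modulo a uniformizer (cf.\ Lemma~\ref{lem:first}).}
All the $V_j$ are close to the reduction of $V$. If $\mu(V)=0$, their union
therefore has bounded degree, and $V$ is preperiodic. This argument also works
over finitely generated fields, where it gives Theorem~\ref{thm:B}.
\item \textbf{Congruences modulo high powers (cf.\ Proposition~\ref{prop:witt}).}
Witt coordinates show that the $V_j$ become close to one another. If $\mu(V)$ is
small, the sum of the degrees in a tail of the orbit is then bounded by a
constant times its first term. These sums must decrease geometrically, which
contradicts the bounds coming from the first congruence.
\end{itemize}
A reduction of high multiplicity delays both congruences. Waiting until this
effect disappears would give the exponent $2+\varepsilon$. The estimate of
Section~\ref{sec:red} shortens the wait and gives $1+\varepsilon$.

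\begin{remark}
We do not remove the $\varepsilon$, so the dynamical Lehmer conjecture itself is
not proved for these maps. The method gives no information on the Bogomolov
problem for general endomorphisms, or on forward orbits of points.
\end{remark}

\subsection{Notation}

\begin{itemize}
\item A variety is a reduced closed subscheme of $\bP^N$. The integer $r$
satisfies $0\leq r<N$, and $b(D)\coloneqq\binom{D+r}{r}$. Note that
$b(nD)\leq n^rb(D)$ for $n\geq1$.
\item The field $K$ carries a discrete valuation $v$ of residue characteristic
$p$, with uniformizer $\pi$ and $v(\pi)=1$. We write $\cO$ for the ring of
integers of the completion $K_v$, and $k$ for the residue field.
\item A \emph{primitive point} is a vector $y\in\overline{K_v}^{N+1}$ with
$\min_iv(y_i)=0$.
\item We write $x=(x_0,\dots,x_N)$. A bar denotes reduction modulo $\pi$, and a
subscript $D$ denotes the part of degree $D$.
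\item In Sections \ref{sec:tube}--\ref{sec:orbit}, $f$ is defined over $K$ and is
a lift of Frobenius at $v$, with $F$ and $q$ as in Definition~\ref{def:lift}.
The map $F$ preserves primitive points. We put $\varphi(s)\coloneqq s\circ F$
for $s\in\cO[x]$. If $\bar s$ has coefficients in $\bF_q$, then
\begin{equation}\label{eq:frob}
\varphi^j(s)\equiv s^{q^j}\pmod\pi\qquad(j\geq0).
\end{equation}
\end{itemize}

\section{Small subvarieties in a tube}\label{sec:tube}

In this section, $K$ is a finite extension of $K_0=\bQ(\tau_1,\dots,\tau_d)$,
where the $\tau_i$ are independent variables, and $v$ restricts to a multiple of
the $p$-adic Gauss valuation of $K_0$. The case $d=0$ is that of a number field.

\subsection{Heights and a spanning set of small forms}

We use Moriwaki's heights (cf.\ \cite{Mo}, \cite[Chapter 3]{ChMo}). Consider the
following absolute values on $K_0$.
\begin{itemize}
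\item For each prime $\ell$, the $\ell$-adic Gauss absolute value, with mass $1$.
\item For each non-constant irreducible $P\in\bZ[\tau]$, up to sign, the absolute
value $a\mapsto \mathrm M(P)^{-\operatorname{ord}_P(a)}$, with mass $1$. Here
$\mathrm M(P)\geq1$ is the Mahler measure.
\item The absolute values $a\mapsto|a(z)|$, where $z\in(S^1)^d$ has algebraically
independent coordinates, with the Haar probability measure.
\end{itemize}
By unique factorization in $\bZ[\tau]$, the integral of $\log|a|$ is zero for
every $a\in K_0^\times$.

A \emph{place} $\sigma$ of a finite extension $M/K$ is a $K_0$-embedding of $M$
into an algebraic closure of the completion of $K_0$ at one of these absolute
values. We divide the mass equally among the $[M:K_0]$ embeddings. Taking norms
gives the product formula $\int\log|a|_\sigma=0$ for $a\in M^\times$. The number
\[
\kappa\coloneqq-\int_{\sigma\mid v}\log|\pi|_\sigma
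\]
is positive and independent of $M$.

Write $\|y\|_\sigma=\max_i|y_i|_\sigma$. By the Nullstellensatz, there is an
integrable function $c_\sigma\geq0$, depending only on $\sigma|_K$, such that
$\bigl|\log\|F(y)\|_\sigma-q\log\|y\|_\sigma\bigr|\leq c_\sigma$ for all $y\neq0$.
Hence $G_\sigma(y)\coloneqq\lim_nq^{-n}\log\|F^n(y)\|_\sigma$ exists and satisfies
\begin{equation}\label{eq:green}
G_\sigma\circ F=qG_\sigma,\qquad
\bigl|G_\sigma(y)-\log\|y\|_\sigma\bigr|\leq c_\sigma.
\end{equation}
For $\sigma\mid v$ one has $G_\sigma(y)=\log\|y\|_\sigma$. The canonical height is
$\hh(y)\coloneqq\int G_\sigma(y)$. It is a non-negative function on
$\bP^N(\overline K)$ with $\hh\circ f=q\hh$, so it vanishes at preperiodic points.
We define $\mu$ as in the introduction. Then $\mu(f(V))\leq q\mu(V)$, and the
essential minimum of a finite union is at most the maximum of those of its
members.

The next construction is the one used in \cite{Ba,Lo}.

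\begin{lemma}\label{lem:span}
Put $d_0=(N+1)(q-1)$. For every $D\geq1$, the space $K[x]_D$ is spanned by
$v$-integral forms $s$ such that, for all $y\neq0$ and all places $\sigma$,
\[
\log|s(y)|_\sigma\leq D\,G_\sigma(y)+d_0(1+\log_qD)\,c_\sigma.
\]
\end{lemma}

\begin{proof}
The $F_i$ form a regular sequence, so $K[x]/(F_0,\dots,F_N)$ vanishes in degrees
greater than $d_0$. Thus $K[x]$ is generated as a $K[F_0,\dots,F_N]$-module by the
monomials of degree at most $d_0$. A form of degree $D$ is therefore a sum of
terms $u\cdot(P\circ F)$, where $u$ is such a monomial and $P$ is a form of degree
at most $D/q$. By induction, $K[x]_D$ is spanned by the products
\[
s=\prod_{0\leq j\leq\log_qD}u_j\circ F^j,\qquad\sum_jq^j\deg u_j=D,
\]
where the $u_j$ are monomials of degree at most $d_0$. By \eqref{eq:green}, we
have $\log|u_j(F^j(y))|_\sigma\leq\deg(u_j)\,(q^jG_\sigma(y)+c_\sigma)$. Summing
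over $j$ gives the inequality.
\end{proof}

\subsection{The degree bound}

Let $W$ be a variety of pure dimension $r$ over a perfect field, with Hilbert
function $H_W$. Chardin's theorem \cite{Ch} states that
\begin{equation}\label{eq:upper}
H_W(D)\leq\deg(W)\,b(D)\qquad(D\geq0).
\end{equation}
In characteristic $0$, a general linear projection maps $W$ onto a hypersurface
of degree $\deg W$ in $\bP^{r+1}$. No nonzero form of smaller degree vanishes on
this hypersurface, so
\begin{equation}\label{eq:lower}
H_W(D)\geq\binom{D+r+1}{r+1}\geq\frac DN\,b(D)\qquad(D<\deg W).
\end{equation}

\begin{definition}
Let $J\subset\cO[x]$ be a homogeneous ideal, with image $\bar J\subset k[x]$. We
say that $J$ has \textbf{size at most $\eta$} if
$\dim_k(k[x]/\bar J)_D\leq\eta\,b(D)$ for all $D\geq0$. A variety
$W\subset\bP^N_K$ lies in the \textbf{tube of $J$ of depth $\lambda$} if
$v(s(y))\geq\lambda$ for every form $s\in J$ and every primitive point $y$ on $W$.
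\end{definition}

\begin{proposition}\label{prop:tube}
There is a constant $C\geq1$, depending only on $K/K_0$, $v$ and $F$, with the
following property. Let $\eta,\lambda\geq1$, and put
\[
\Delta(\eta,\lambda)\coloneqq C\eta\Bigl(1+\frac{\log2\eta}{\lambda}\Bigr)^{N+1}.
\]
Let $W\subset\bP^N_K$ be a variety of pure dimension $r$ that lies in the tube of
depth $\lambda$ of an ideal $J$ of size at most $\eta$. If
$\mu(W)<1/\Delta(\eta,\lambda)$, then $\deg W\leq\Delta(\eta,\lambda)$.
\end{proposition}

\begin{proof}
Let $C_1\geq1$ be a constant, to be fixed at the end. Let $T$ be the least power
of $p$ with $T\geq C_1(1+\lambda^{-1}\log2\eta)$, and put
$D=\lceil2NT^{N+1}\eta\rceil$. Choose $C$ in terms of $C_1$, $p$ and $N$ so that
$D\leq\Delta(\eta,\lambda)$. Assume for contradiction that
$\deg W>\Delta(\eta,\lambda)$.

Let $J'$ be the ideal generated by the $T$-th powers of the forms in $J$. Then $W$
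lies in the tube of $J'$ of depth $T\lambda$. The ideal $\bar J'$ is obtained from
$\bar J$ by raising coefficients to the $T$-th power, which preserves the Hilbert
function, and then substituting $x_i^T$ for $x_i$. Since $k[x]$ is free of rank
$T^{N+1}$ over $k[x_0^T,\dots,x_N^T]$, with a basis of monomials, we get
\[
n_0\coloneqq\dim_k(k[x]/\bar J')_D\leq T^{N+1}\eta\,b(D).
\]
By \eqref{eq:lower}, the integer $n\coloneqq H_W(D)$ satisfies $n\geq2n_0$.

The points of height at most $1/D$ are Zariski dense in $W$. We can therefore
choose such points $y_1,\dots,y_n$, and forms $s_1,\dots,s_n$ of degree $D$ from
Lemma~\ref{lem:span}, with
\[
\Theta\coloneqq\det\bigl(s_i(y_j)\bigr)\neq0.
\]
At every place $\sigma$, expansion of the determinant gives
\begin{equation}\label{eq:allplaces}
\log|\Theta|_\sigma\leq D\sum_jG_\sigma(y_j)+nd_0(1+\log_qD)\,c_\sigma
+\epsilon_\sigma\,n\log n,
\end{equation}
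where $\epsilon_\sigma$ is $1$ if $\sigma$ is archimedean and $0$ otherwise.

Now let $\sigma\mid v$. Since $W$ is defined over $K$, the vectors $\sigma(y_j)$
are multiples of primitive points on $W$. By Nakayama's lemma, $\cO[x]_D$ has a
basis in which all but $n_0$ elements belong to $J'$. The $s_i$ have integral
coordinates in this basis, and any $n$ basis elements include at least $n-n_0$
elements of $J'$. The Cauchy--Binet formula yields
\begin{equation}\label{eq:atv}
\log|\Theta|_\sigma\leq D\sum_jG_\sigma(y_j)+(n-n_0)\,T\lambda\log|\pi|_\sigma.
\end{equation}

Integrate \eqref{eq:atv} over the places above $v$ and \eqref{eq:allplaces} over
the other places. Use the product formula, together with $D\hh(y_j)\leq1$,
$n\leq(D+1)^N$ and $n-n_0\geq n/2$. After division by $n$, this gives
\[
\tfrac12\kappa T\lambda\leq C_2\log2D\leq C_3(1+\log T+\log2\eta),
\]
with $C_2$ and $C_3$ independent of $C_1$. On the other hand, $T\lambda\geq T\geq C_1$
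and $T\lambda\geq C_1\log2\eta$. For large $C_1$, the number $\kappa T\lambda/4$
thus exceeds both $C_3(1+\log T)$ and $C_3\log2\eta$. This is a contradiction.
\end{proof}

\section{Thickenings of the reduction of a subvariety}\label{sec:red}

In this section and the next, $K$ is a number field and $k=\bF_q$. We fix a
$K$-irreducible variety $V$ of dimension $r$ and a real number $\delta\geq\deg V$.
Our goal is to estimate the number of conditions that a form must satisfy in order
to have valuation at least $\alpha$ on $V$, when $\alpha$ is small.

\subsection{The generic valuations}

Let $\breve K$ be the completed maximal unramified extension of $K_v$, with ring
of integers $\breve\cO$ and residue field $\bar k$. Let $A$ be the image of
$\breve\cO[x]$ in the homogeneous coordinate ring of $V_{\breve K}$. It is flat
over $\breve\cO$, so $A/\pi A$ has Hilbert function $H_V$. Let $I\subset\bar k[x]$
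be the radical of the ideal defining $A/\pi A$, and let $\rho$ be the degree of the
variety defined by $I$. Thus $1\leq\rho\leq\delta$.

Choose linear forms $t_0,\dots,t_r\in\breve\cO[x]$ that reduce to a system of
parameters of $A/\pi A$. Then $A$ is finite over the polynomial ring
$\breve\cO[t]$. It is torsion-free over this ring, because $V_{\breve K}$ is
reduced and has pure dimension $r$. The algebra
$\mathcal A\coloneqq A\otimes_{\breve\cO[t]}\breve K(t)$ is a product of fields,
of total degree $\deg V$ over $\breve K(t)$.

Let $w$ run through the extensions of the Gauss valuation of $\breve K(t)$ to these
fields, normalized by $w(\pi)=1$. Write $e_w$ for the ramification index and $n_w$
for the residue degree. Then
\begin{equation}\label{eq:ef}
\sum_we_wn_w\leq\delta.
\end{equation}
For $s\in\mathcal A$, put $\nu(s)\coloneqq\min_ww(s)$. Let $\fp_w\subset\bar k[x]$
be the prime ideal formed by the reductions of the polynomials
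$s\in\breve\cO[x]$ with $w(s)>0$.

\begin{lemma}\label{lem:gauss}
\begin{enumerate}
\item If $s\in\breve\cO[x]$ and $y$ is a primitive point on $V$, then
$v(s(y))\geq\nu(s)$.
\item One has $I=\bigcap_w\fp_w$. Each $\fp_w$ is homogeneous, and defines a
variety of dimension $r$ and of degree at most $n_w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y^{\deg V}+c_1Y^{\deg V-1}+\dotsb$ be the characteristic polynomial of $s$ on
$\mathcal A$. Its coefficients lie in the normal ring $\breve\cO[t]$, and it
vanishes at $s$ in $A$. Its Newton polygon gives $\nu(s)=\min_jv(c_j)/j$, where
$v$ also denotes the Gauss valuation. Thus $s(y)$ is a root of a monic polynomial
whose $j$-th coefficient has valuation at least $j\nu(s)$. This proves (1).

If $\nu(s)>0$, then $\pi$ divides every $c_j$, so $s$ is nilpotent in $A/\pi A$.
The converse is clear, and hence $I=\bigcap_w\fp_w$. The domain $\bar k[x]/\fp_w$
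contains $\bar k[t]$ and is finite over it, so it has dimension $r+1$. Therefore
$\fp_w$ is a minimal prime of $I$, and is homogeneous. The rank of
$\bar k[x]/\fp_w$ over $\bar k[t]$ is at most $n_w$, which proves (2).
\end{proof}

For $0<\alpha\leq1$, let $I_\alpha$ be the ideal spanned by the reductions of the
forms $s\in\breve\cO[x]$ with $\nu(s)\geq\alpha$. Since $\alpha\leq1$, every lift
$s$ of a form in $I_\alpha$ satisfies $\nu(s)\geq\alpha$. We also put
\[
I'_\alpha\coloneqq\bigcap_{e_w\leq1/\alpha}\fp_w,
\]
an empty intersection being the unit ideal. Then $I_\alpha\subset I\subset I'_\alpha$.

The valuations $w$ correspond to the minimal primes over $\pi$ in the normalization
of $A$, so they do not depend on $t$. The three ideals are therefore stable under
$\operatorname{Gal}(\bar k/k)$. They descend to $k[x]$, and we keep the same
notation for the descended ideals.

\subsection{Hilbert functions of the thickenings}

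\begin{proposition}\label{prop:thick}
For $0<\alpha\leq1$ and $D\geq0$, one has
\[
\dim(k[x]/I_\alpha)_D\leq(\rho+\alpha\delta)\,b(D),\qquad
\dim(I'_\alpha/I_\alpha)_D\leq2\alpha\delta\,b(D).
\]
\end{proposition}

\begin{proof}
We work over $\bar k$. By \eqref{eq:upper}, we have
$\dim(\bar k[x]/I)_D\leq\rho\,b(D)$. The quotient $I'_\alpha/I$ embeds in
$\bar k[x]/\bigcap_{e_w>1/\alpha}\fp_w$. By Lemma~\ref{lem:gauss} and
\eqref{eq:ef}, the corresponding variety has degree at most $\alpha\delta$, so
$\dim(I'_\alpha/I)_D\leq\alpha\delta\,b(D)$. It remains to prove that
\begin{equation}\label{eq:nil}
\dim(I/I_\alpha)_D\leq\alpha\delta\,b(D).
\end{equation}

For $\beta\in\bQ$, put
\[
E_\beta\coloneqq\{s\in\mathcal A:\nu(s)\geq\beta\}/\{s\in\mathcal A:\nu(s)>\beta\}.
\]
This is a $\bar k(t)$-vector space. Its dimension is at most the sum of the $n_w$
for which $e_w\beta\in\bZ$. The interval $(0,\alpha)$ contains at most $\alpha e_w$
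multiples of $1/e_w$, so \eqref{eq:ef} gives
\[
\sum_{0<\beta<\alpha}\dim_{\bar k(t)}E_\beta\leq\alpha\delta.
\]
Let $U_\beta\subset E_\beta$ be the image of $\{s\in A_D:\nu(s)\geq\beta\}$. The
spaces $U_\beta$ with $0<\beta<\alpha$ are the graded pieces of a finite filtration
of $(I/I_\alpha)_D$. Hence \eqref{eq:nil} follows from the inequality
\begin{equation}\label{eq:piece}
\dim_{\bar k}U_\beta\leq b(D)\dim_{\bar k(t)}E_\beta,
\end{equation}
which we prove by counting leading exponents, as in the construction of Okounkov
bodies.

Extend the Gauss valuation to an algebraic closure $\Omega$ of $\breve K(t)$. Its
residue field $\widetilde\Omega$ is algebraic over $\bar k(t)$. Fix a rational power
$\pi^\beta\in\Omega$. The $\deg V$ homomorphisms $\iota\colon\mathcal A\to\Omega$
over $\breve K(t)$ define a $\bar k(t)$-linear injection
\[
E_\beta\longrightarrow\widetilde\Omega^{\deg V},\qquad
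s\longmapsto\bigl(\text{residue of }\iota(s)/\pi^\beta\bigr)_\iota.
\]
Let $\omega$ be the valuation of $\bar k(t)$ that sends a polynomial to its
lexicographically least exponent in $\bZ^{r+1}$. Extend it to $\widetilde\Omega$,
with values in $\bQ^{r+1}$. Define $\omega$ on $E_\beta$ as the minimum over the
coordinates.

Suppose that $s\in A_D$ has nonzero image $u\in U_\beta$. The coefficient $c_j$ of
its characteristic polynomial is a form of degree $jD$. The coordinates of $u$ are
all the roots of the monic polynomial whose $j$-th coefficient is the residue
$\tilde c_j\in\bar k[t]_{jD}$ of $c_j/\pi^{j\beta}$. Consequently
$\omega(u)=\min_j\omega(\tilde c_j)/j$ lies in
\[
\Sigma\coloneqq\{\gamma\in\bQ_{\geq0}^{r+1}:\gamma_0+\dots+\gamma_r=D\}.
\]
Write $g(\gamma)$ for the $\bar k$-dimension of
$\{u\in E_\beta:\omega(u)\geq\gamma\}/\{u\in E_\beta:\omega(u)>\gamma\}$. Filtering
$U_\beta$ by $\omega$ shows that $\dim_{\bar k}U_\beta\leq\sum_{\gamma\in\Sigma}g(\gamma)$.

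Multiplication by Laurent monomials shows that $g(\gamma)$ depends only on the class
of $\gamma$ modulo $\bZ^{r+1}$. Choose one $\gamma$ in each class, and lift a basis
of each of the corresponding quotients to $E_\beta$. These lifts are linearly
independent over $\bar k(t)$. Indeed, in a nontrivial relation the terms of least
value would belong to a single class, and their leading coefficients would give a
relation over $\bar k$ in one of the quotients. The sum of $g$ over the classes is
therefore at most $\dim_{\bar k(t)}E_\beta$.

Finally, each class meets $\Sigma$ in at most $b(D)$ points. The integer parts of
these points are distinct vectors of $\bZ_{\geq0}^{r+1}$ with the same coordinate
sum, and this sum is at most $D$. This proves \eqref{eq:piece}.
\end{proof}

\section{Congruences along an orbit}\label{sec:orbit}

We keep the notation of Section~\ref{sec:red}. Since $k=\bF_q$, the congruence
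\eqref{eq:frob} holds for every $s\in\cO[x]$. Put $V_j\coloneqq f^j(V)$ and
$\delta_j\coloneqq\deg V_j$. As $f$ is finite, each $V_j$ is $K$-irreducible of
dimension $r$. We fix an integer $a\geq0$ and put $\alpha\coloneqq q^{-a}$.

\subsection{Congruences modulo a uniformizer}

\begin{lemma}\label{lem:first}
\begin{enumerate}
\item One has $\delta_j\geq\rho$ for every $j\geq0$.
\item The preimage $J_1\subset\cO[x]$ of $I_\alpha$ has size at most
$\rho+\alpha\delta$. For $j\geq a$, the variety $V_j$ lies in its tube of depth $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
If a form $s\in\cO[x]$ vanishes on $V_j$, then $\varphi^j(s)$ vanishes on $V$. By
\eqref{eq:frob}, we get $\bar s^{q^j}\in I$, and so $\bar s\in I$. Thus
$H_{V_j}(D)\geq\dim(k[x]/I)_D$ for all $D$, which gives (1).

The bound on the size in (2) is part of Proposition~\ref{prop:thick}. Let $s$ be a
form in $J_1$ and let $y$ be a primitive point on $V$. Lemma~\ref{lem:gauss} gives
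$v(s(y))\geq\alpha$. For $j\geq a$, we deduce that
$s(F^j(y))\equiv s(y)^{q^j}\equiv0\pmod\pi$. Every primitive point on $V_j$ is of
the form $F^j(y)$, so (2) follows.
\end{proof}

\subsection{Congruences modulo high powers}

Let $\mathbf W$ be the functor of ramified Witt vectors for $(\cO,\pi)$, and let
$\mathbf W_m$ be its truncation of length $m$ (cf.\ \cite[\S1.2]{FF}). The map
$\varphi$ is an $\cO$-algebra endomorphism of the $\pi$-torsion-free ring $\cO[x]$
that lifts the $q$-th power map. By Dwork's lemma, there is a unique $\cO$-algebra
homomorphism $\cO[x]\to\mathbf W(\cO[x])$, $s\mapsto(s_0,s_1,\dots)$, such that
\begin{equation}\label{eq:ghost}
\varphi^n(s)=\sum_{l=0}^n\pi^ls_l^{q^{n-l}}\qquad(n\geq0).
\end{equation}
If $s$ is a form of degree $D$, then $s_l$ is a form of degree $q^lD$.

For $m\geq1$, let $J_m$ be the ideal spanned by the forms in the kernel of
\[
\cO[x]\longrightarrow\mathbf W_m(k[x]/I_\alpha).
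\]
A form $s$ belongs to $J_m$ if and only if $s_0,\dots,s_{m-1}\in J_1$.

\begin{proposition}\label{prop:witt}
Let $m\geq1$ and $i\geq a+m$.
\begin{enumerate}
\item The variety $V_i$ lies in the tube of $J_m$ of depth $m$.
\item The ideal $J_m$ has size at most $\delta_i+2mq^{mr}\alpha\delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $j=i-m+1$, so that $j\geq a$. Applying $\varphi^j$ to \eqref{eq:ghost} with
$n=m-1$ gives
\begin{equation}\label{eq:expand}
\varphi^i(s)=\sum_{l=0}^{m-1}\pi^l\,\varphi^j(s_l)^{q^{m-1-l}}.
\end{equation}
Note that $l+q^{m-1-l}\geq m$ for $0\leq l<m$. If $s$ is a form in $J_m$, then by
Lemma~\ref{lem:first} each $\varphi^j(s_l)$ has valuation at least $1$ at every
primitive point on $V$. Every term of \eqref{eq:expand} then has valuation at least
$m$ at these points, which proves (1).

For (2), let $\Lambda\subset\cO[x]_D$ be the module of forms of degree $D$ that
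vanish on $V_i$. We claim that
\begin{equation}\label{eq:claim}
\bar s_0,\dots,\bar s_{m-1}\in I'_\alpha\qquad\text{for every }s\in\Lambda.
\end{equation}
Fix $w$ with $e_w\leq q^a$, and let $g\in\cO[x]$. If $\bar g\in\fp_w$, then
$w(g)\geq1/e_w\geq q^{-a}$, and \eqref{eq:frob} gives $w(\varphi^j(g))\geq1$. If
$\bar g\notin\fp_w$, then \eqref{eq:frob} gives $w(\varphi^j(g))=0$.

Suppose that $\bar s_l\notin\fp_w$ for some $l<m$, and let $l_0$ be the least such
index. In \eqref{eq:expand}, the terms with $l<l_0$ have $w$-valuation at least $m$.
The term with $l=l_0$ has valuation exactly $l_0$, and the later terms have
valuation greater than $l_0$. Hence $w(\varphi^i(s))=l_0$. This is impossible,
because $\varphi^i(s)$ vanishes on $V$. The claim follows.

By \eqref{eq:claim}, the $\cO$-module $\Lambda/(\Lambda\cap J_m)$ injects, as a set,
into the finite set $\prod_{l<m}(I'_\alpha/I_\alpha)_{q^lD}$. Comparing
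cardinalities and using Proposition~\ref{prop:thick}, we find that its length is at
most
\[
\sum_{l<m}2\alpha\delta\,b(q^lD)\leq2mq^{mr}\alpha\delta\,b(D).
\]
The module $\cO[x]_D/\Lambda$ is free, of rank at most $\delta_ib(D)$ by
\eqref{eq:upper}. Thus $(\cO[x]/J_m)_D$ is generated by at most
$(\delta_i+2mq^{mr}\alpha\delta)\,b(D)$ elements. Reducing modulo $\pi$ proves (2).
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Replacing $f$ by an iterate changes neither $\hh$ nor the set of preperiodic
subvarieties. A linear change of coordinates preserves degrees and transports $\hh$.
After a finite extension of $K$, each irreducible component of $V$ is still
non-preperiodic, with degree at most $\deg V$ and essential minimum $\mu(V)$. We may
therefore assume that $f$ is a lift of Frobenius at a place $v$ of $K$. A further
iteration gives $k\subset\bF_q$, and a further extension gives $k=\bF_q$. None of
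these changes depends on $V$.

Since $V$ is not preperiodic, its dimension $r$ is less than $N$ and the $V_j$ are
distinct. Put $\delta=\max(\deg V,\delta_*)$. The constant
$\delta_*=\delta_*(f,K,\varepsilon)\geq3$ is chosen large enough for
\eqref{eq:large} below. With $C$ as in Proposition~\ref{prop:tube}, set
\[
m=\lceil\varepsilon\log\delta\rceil,\qquad L=2C(1+\log4\delta)^{N+1},\qquad
B=2C(1+2/\varepsilon)^{N+1}.
\]
As $B$ does not depend on $\delta$, a large value of $\delta_*$ ensures that
\begin{equation}\label{eq:large}
4L\leq\delta\qquad\text{and}\qquad L\,(1-1/B)^m\leq L\,\delta^{-\varepsilon/B}<1.
\end{equation}
Let $\rho$ be as in Section~\ref{sec:red}. Let $a$ be the least integer with
$q^a\geq2mq^{mr}\delta/\rho$, and put $\alpha=q^{-a}$ and $n=a+2m$. Then $a\geq1$ and
\begin{equation}\label{eq:choice}
2mq^{mr}\alpha\delta\leq\rho,\qquad q^n\rho\leq2mq^{m(r+2)+1}\delta.
\end{equation}
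We claim that
\begin{equation}\label{eq:goal}
q^n\mu(V)\geq\frac1{BL\rho}.
\end{equation}

Assume the contrary. For $a\leq i\leq n$, put
\[
W_i\coloneqq V_i\cup V_{i+1}\cup\dots\cup V_n,\qquad
S_i\coloneqq\deg W_i=\delta_i+\dots+\delta_n.
\]
Then $\mu(W_i)\leq q^n\mu(V)<1/(BL\rho)$.

By Lemma~\ref{lem:first} and \eqref{eq:choice}, the variety $W_a$ lies in the tube of
depth $1$ of an ideal of size at most $2\rho$. Since $\Delta(2\rho,1)\leq L\rho$,
Proposition~\ref{prop:tube} gives
\begin{equation}\label{eq:stage1}
S_a\leq L\rho.
\end{equation}

Now let $a+m\leq i<n$. We have $\rho\leq\delta_i$ by Lemma~\ref{lem:first}. By
Proposition~\ref{prop:witt} and \eqref{eq:choice}, the variety $W_i$ therefore lies in
the tube of depth $m$ of an ideal of size at most $2\delta_i$. From \eqref{eq:stage1}
and \eqref{eq:large}, we get $4\delta_i\leq4L\delta\leq\delta^2$. Consequently
\[
\Delta(2\delta_i,m)\leq2C\delta_i\Bigl(1+\frac{2\log\delta}m\Bigr)^{N+1}
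\leq B\delta_i\leq BL\rho.
\]
Proposition~\ref{prop:tube} applies again and gives $S_i\leq B\delta_i$. Thus
\[
S_{i+1}=S_i-\delta_i\leq(1-1/B)\,S_i.
\]
Combining these $m$ inequalities with \eqref{eq:stage1}, we obtain
\[
\rho\leq\delta_n=S_n\leq(1-1/B)^mS_{a+m}\leq(1-1/B)^mL\rho.
\]
This contradicts \eqref{eq:large}, so \eqref{eq:goal} holds.

By \eqref{eq:goal} and \eqref{eq:choice},
\[
\mu(V)^{-1}\leq2BLm\,q^{m(N+1)+1}\,\delta
\leq C'\,\delta^{1+\varepsilon(N+1)\log q}(\log\delta)^{N+2},
\]
where $C'$ depends only on $f$, $K$ and $\varepsilon$. Since
$\delta\leq\delta_*\deg V$ and $\varepsilon>0$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We may assume that $r=\dim V<N$. Consider the forms over the valuation ring of $\bC_p$
that vanish on $V$. Their reductions span an ideal of $\overline{\bF}_p[x]$ whose
quotient has Hilbert function $H_V$, because a finitely generated torsion-free module
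over a valuation ring is free. Choose such forms $g_1,\dots,g_u$ whose reductions
generate this ideal.

Let $R$ be a finitely generated subring of the valuation ring of $\bC_p$ that contains
the coefficients of $F$, of the $g_i$ and of a set of equations for $V$, as well as
coordinates for the points of $S$. Let $K$ be its fraction field, and let $d$ be the
transcendence degree of $K/\bQ$. The elements of $R$ of positive valuation form an
ideal $\mathfrak m$. The quotient $R/\mathfrak m$ is a finitely generated subring of
$\overline{\bF}_p$, so it is a finite field.

The normalized blow-up of $\operatorname{Spec}R$ at $\mathfrak m$ is an integral scheme
of finite type over $\bZ$, of dimension $d+1$. A component of its exceptional divisor
defines a discrete valuation $v$ of $K$ that is non-negative on $R$ and positive on
$\mathfrak m$. Its residue field $k$ has transcendence degree $d$ over $\bF_p$. Lift a
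transcendence basis of $k/\bF_p$ to $\tau_1,\dots,\tau_d\in K$. These elements form a
transcendence basis of $K/\bQ$, and $v$ restricts to a multiple of the Gauss valuation
of $\bQ(\tau_1,\dots,\tau_d)$. Moreover $F_i\equiv x_i^q\pmod{\mathfrak m}$, so $f$ is
a lift of Frobenius at $v$. We are thus in the setting of Section~\ref{sec:tube}.

Let $\overline K$ be the algebraic closure of $K$ in $\bC_p$. For each $j>i\geq0$, the
equation $f^j(y)=f^i(y)$ has finitely many solutions, since $f$ has degree at least $2$.
The preperiodic points therefore lie in $\bP^N(\overline K)$, and they have height $0$.
The sets $f^{-n}(S)$ are finite subsets of $\bP^N(\overline K)$, and their points have
height at most $q^{-n}\sum_{y\in S}\hh(y)$. As $r\geq1$, a Zariski dense subset of $V$
remains dense when finitely many points are removed. The hypothesis now implies that
$\mu(V)=0$.

Replace $f$ by an iterate so that $R/\mathfrak m\subset\bF_q$. Let $J\subset\cO[x]$ be
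the ideal generated by the $g_i$. The Hilbert function of $k[x]/\bar J$ is $H_V$, so $J$
has size at most $\eta$ for some $\eta\geq1$. For every primitive point $y$ on $V$ and
every $j\geq0$, the congruence \eqref{eq:frob} gives
\[
g_i(F^j(y))\equiv g_i(y)^{q^j}=0\pmod\pi.
\]
Hence, for every $n$, the variety $V\cup f(V)\cup\dots\cup f^n(V)$ lies in the tube of
$J$ of depth $1$. It has pure dimension $r$ and essential minimum $0$. By
Proposition~\ref{prop:tube}, its degree is at most $\Delta(\eta,1)$, independently of
$n$. Only finitely many of the $f^j(V)$ can be distinct, so $V$ is preperiodic.
\end{proof}

\begin{thebibliography}{GNY18}

\bibitem[AD99]{AD} F.~Amoroso and S.~David, \emph{Le probl\`eme de Lehmer en dimension
sup\'erieure}, J. Reine Angew. Math. \textbf{513} (1999).

\bibitem[Bak06]{Ba} M.~Baker, \emph{A lower bound for average values of dynamical Green's
functions}, Math. Res. Lett. \textbf{13} (2006).

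\bibitem[CS93]{CaSi} G.~Call and J.~Silverman, \emph{Canonical heights on varieties with
morphisms}, Compositio Math. \textbf{89} (1993).

\bibitem[CS82]{CaSt} D.~Cantor and E.~Straus, \emph{On a conjecture of D.~H.~Lehmer},
Acta Arith. \textbf{42} (1982).

\bibitem[Cha89]{Ch} M.~Chardin, \emph{Une majoration de la fonction de Hilbert et ses
cons\'equences pour l'interpolation alg\'ebrique}, Bull. Soc. Math. France \textbf{117} (1989).

\bibitem[CM20]{ChMo} H.~Chen and A.~Moriwaki, \emph{Arakelov geometry over adelic curves},
Lecture Notes in Math. 2258, Springer, 2020.

\bibitem[DH00]{DH} S.~David and M.~Hindry, \emph{Minoration de la hauteur de N\'eron--Tate
sur les vari\'et\'es ab\'eliennes de type C.M.}, J. Reine Angew. Math. \textbf{529} (2000).

\bibitem[Dob79]{Do} E.~Dobrowolski, \emph{On a question of Lehmer and the number of
irreducible factors of a polynomial}, Acta Arith. \textbf{34} (1979).

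\bibitem[DFR23]{DFR} R.~Dujardin, C.~Favre and M.~Ruggiero, \emph{On the dynamical
Manin--Mumford conjecture for plane polynomial maps}, preprint, 2023.

\bibitem[Fak14]{Fa} N.~Fakhruddin, \emph{The algebraic dynamics of generic endomorphisms of
$\mathbb P^n$}, Algebra Number Theory \textbf{8} (2014).

\bibitem[FF18]{FF} L.~Fargues and J.-M.~Fontaine, \emph{Courbes et fibr\'es vectoriels en
th\'eorie de Hodge $p$-adique}, Ast\'erisque \textbf{406} (2018).

\bibitem[GNY18]{GNY} D.~Ghioca, K.~Nguyen and H.~Ye, \emph{The dynamical Manin--Mumford
conjecture and the dynamical Bogomolov conjecture for endomorphisms of $(\mathbb P^1)^n$},
Compos. Math. \textbf{154} (2018).

\bibitem[GTZ11]{GTZ} D.~Ghioca, T.~Tucker and S.~Zhang, \emph{Towards a dynamical
Manin--Mumford conjecture}, Int. Math. Res. Not. (2011).

\bibitem[HS21]{HS} P.~Habegger and H.~Schmidt, \emph{Lower bounds for the canonical height of
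a unicritical polynomial and capacity}, preprint, 2021.

\bibitem[Loo24]{Lo} N.~Looper, \emph{Arakelov--Green's functions for dynamical systems on
projective varieties}, preprint, 2024.

\bibitem[MS14]{MS} A.~Medvedev and T.~Scanlon, \emph{Invariant varieties for polynomial
dynamical systems}, Ann. of Math. \textbf{179} (2014).

\bibitem[Mor00]{Mo} A.~Moriwaki, \emph{Arithmetic height functions over finitely generated
fields}, Invent. Math. \textbf{140} (2000).

\bibitem[Sil07]{Si} J.~Silverman, \emph{The arithmetic of dynamical systems},
Grad. Texts in Math. 241, Springer, 2007.

\bibitem[Ull98]{Ul} E.~Ullmo, \emph{Positivit\'e et discr\'etion des points alg\'ebriques des
courbes}, Ann. of Math. \textbf{147} (1998).

\bibitem[Xie18]{Xi} J.~Xie, \emph{Algebraic dynamics of the lifts of Frobenius},
Algebra Number Theory \textbf{12} (2018).

\bibitem[Yua08]{Yu} X.~Yuan, \emph{Big line bundles over arithmetic varieties},
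Invent. Math. \textbf{173} (2008).

\bibitem[Zha95a]{Zh95a} S.~Zhang, \emph{Positive line bundles on arithmetic varieties},
J. Amer. Math. Soc. \textbf{8} (1995).

\bibitem[Zha95b]{Zh95b} S.~Zhang, \emph{Small points and adelic metrics},
J. Algebraic Geom. \textbf{4} (1995).

\bibitem[Zha98]{Zh98} S.~Zhang, \emph{Equidistribution of small points on abelian varieties},
Ann. of Math. \textbf{147} (1998).

\end{thebibliography}
\end{document}
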